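\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kA}{\mathcal{A}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kF}{\mathcal{F}}
\newcommand{\kG}{\mathcal{G}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\atanh}{atanh}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\numberwithin{equation}{section}

\title[Random-cluster model on random regular graphs]{\bf Critical window of the random-cluster model on random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
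\keywords{Random-cluster model; Arboreal gas; Random graphs; Critical window; Annealed measure.}
\subjclass[2020]{05C80; 60K35; 82B27}

\begin{document}
\begin{abstract}
Nachmias and Peres \cite{NP} found the scaling limit of critical percolation clusters on random regular graphs, and Can \cite{C} described the critical annealed Ising model on the same graphs. In this paper, we treat the quenched random-cluster model for every cluster weight $0\le q<2$, including the arboreal gas. In the critical window, the cluster sizes divided by $n^{2/3}$ converge to the excursion lengths of Aldous' reflected Brownian motion, reweighted by the exponential of $q-1$ times its renormalized area. We also find the limit law of the partition function, which carries a correction of order $n^{(q-1)/6}$.
\end{abstract}
\maketitle

\section{Introduction}
The random-cluster model puts percolation, the Ising and Potts models and random forests into one family, indexed by a cluster weight $q$. On the complete graph, its phase transition was located by Bollob\'as, Grimmett and Janson \cite{BGJ}, and it is continuous exactly when $q\le2$. The sizes of the nearly critical clusters were estimated in \cite{LL} for $q>1$. Their scaling limit was obtained by Aldous \cite{A} for percolation, and by Martin and Yeo \cite{MY} for forests. Random regular graphs are the first place to test whether this picture survives when the degrees are bounded. The graph is then a source of disorder, and one looks for quenched statements, valid for a typical sample of the graph.

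\vspace{0.2cm}
Let $G=(V,E)$ be a multigraph with $n$ vertices. For $A\subset E$, the components of $(V,A)$ are called clusters. We write $k(A)$ for their number, $|\kC_1|\ge|\kC_2|\ge\ldots$ for their sizes, and
\[c(A)=|A|-n+k(A)\]
for the {\it surplus} of $A$. The random-cluster measure gives to $A$ a probability proportional to $p^{|A|}(1-p)^{|E|-|A|}q^{k(A)}$. In terms of $\tau=p/(p+q(1-p))$, this measure is
\begin{equation}\label{mu}
\mu_n(A)=\frac{P_\tau(A)\,q^{c(A)}}{Z_n},\qquad Z_n=\sum_{A\subset E}P_\tau(A)\,q^{c(A)},
\end{equation}
where $P_\tau(A)=\tau^{|A|}(1-\tau)^{|E|-|A|}$. The usual partition function equals $q^n(1-p+p/q)^{|E|}Z_n$. With the convention $0^0=1$, formula \eqref{mu} also makes sense for $q=0$. It then defines the {\it arboreal gas}, that is, percolation conditioned to have no cycle.

\vspace{0.2cm}
Suppose now that $G$ is the random $d$-regular graph, with $d\ge3$. For $q>2$, the transition is of first order \cite{HJP,BBC,CH}. For $q\le2$, the critical point suggested by the regular tree is
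\[\tau_c=\frac1{d-1},\qquad\textrm{that is,}\qquad p_c=\frac{q}{q+d-2}\quad\textrm{if }q>0.\]
The behavior at this point is understood for two values of $q$. For $q=1$, the transition was studied by Pittel \cite{P}, and Nachmias and Peres \cite{NP} obtained the critical window and the scaling limit of the clusters. For $q=2$, Can \cite{C} proved a limit theorem at scale $n^{3/4}$ for the annealed Ising magnetization, and Prodromidis and Sly \cite{PS} recently treated the quenched one. For the other weights $q<2$, the results we know of concern infinite trees \cite{H,E,Pa}, or parameters at a fixed distance from $p_c$ \cite{BG,Li}. To our knowledge, even the order of the largest critical cluster has remained open. We determine its limit law for all $0\le q<2$.

\vspace{0.2cm}
\noindent{\bf Definition}. Let $B$ be a standard Brownian motion and let $\lambda\in\R$. As in \cite{A}, put
\[W(s)=B(s)+\lambda s-\frac{s^2}2,\qquad R(s)=W(s)-\min_{u\le s}W(u),\]
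and let $\gamma_1\ge\gamma_2\ge\ldots$ be the lengths of the excursions of $R$. The {\it renormalized area} is
\begin{equation}\label{area}
\kA=\lim_{T\to\infty}\left(\int_0^TR(s)\,ds-\frac12\log T\right),
\end{equation}
where the limit is in probability. A {\it test function} is a bounded Lipschitz function $F:\R^k\to\R$, for some $k\ge1$. For such a function, we set
\[\kL(F)=\E\left(e^{(q-1)\kA}F(\gamma_1,\ldots,\gamma_k)\right).\]
We prove in Section 3 that the limit \eqref{area} exists and that $0<\kL(1)<\infty$ for $0\le q<2$.

\subsection{Main results}
The inverse width of the window and the unit of cluster size are
\[L_n=\left(\frac{d(d-1)\,n}{(d-2)^2}\right)^{1/3},\qquad N_n=\left(\frac{d^2n^2}{(d-1)(d-2)}\right)^{1/3}.\]

\begin{theo}\label{main}(Quenched scaling limit of the clusters).
Let $d\ge3$ and $0\le q<2$. Consider the measure \eqref{mu} on the random $d$-regular graph, with $\tau=\tau_n$ satisfying
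\begin{equation}\label{win}
L_n\big((d-1)\tau_n-1\big)\longrightarrow\lambda\in\R.
\end{equation}
Then for every test function $F$,
\[\E_{\mu_n}F\left(\frac{|\kC_1|}{N_n},\ldots,\frac{|\kC_k|}{N_n}\right)\longrightarrow\frac{\kL(F)}{\kL(1)}\]
in probability with respect to the graph. The same holds for the uniform simple $d$-regular graph.
\end{theo}

Thus the exponents $2/3$ and $1/3$ of percolation persist on the whole range $0\le q<2$, and all the limit laws are mutually absolutely continuous. In the partition function, on the other hand, the exponent varies with $q$.

\begin{theo}\label{part}(Limit law of the partition function).
Under the assumptions of Theorem \ref{main}, on the multigraph of Section 2.1, we have $\E(Z_n)\sim\kL(1)L_n^{(q-1)/2}$ and
\[\frac{Z_n}{\E(Z_n)}\ \mathop{\longrightarrow}^{(\mathcal D)}\ \prod_{k\ge1}\left(1+\frac{q-1}{(d-1)^k}\right)^{P_k}e^{-(q-1)/(2k)},\]
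where the $P_k$ are independent Poisson variables with means $(d-1)^k/(2k)$. The limit is almost surely positive and finite.
\end{theo}

For example, $d=3$, $q=0$ and $\tau=\frac12$ is a critical case. So a random cubic graph has of order $n^{-1/6}2^{3n/2}$ spanning forests, and the largest trees of a uniformly chosen one have of order $n^{2/3}$ vertices.

The proof also applies to the complete graph, where the cases $q=1$ and $q=0$ are due to \cite{A} and \cite{MY}.

\begin{theo}\label{comp}(Complete graph).
Let $0\le q<2$ and $n^{1/3}(n\tau_n-1)\to\lambda$. Then on the complete graph with $n$ vertices, for every test function $F$,
\[\E_{\mu_n}F\big(n^{-2/3}|\kC_1|,\ldots,n^{-2/3}|\kC_k|\big)\longrightarrow\kL(F)/\kL(1).\]
\end{theo}

\subsection{Discussion} We comment on the proofs and on the limits of the results.

\vspace{0.2cm}
(i) The starting point is the idea of \cite{C}. One averages over the pairing of the half-edges first, so that the Ising partition function becomes a sum over a single variable, and one expands around the maximum. The random-cluster weight is not local and admits no such reduction. However, the annealed Ising model controls it in two ways. The quartic maximum found in \cite{C} rules out a large surplus (Lemma \ref{ising}). More importantly, when the clusters are explored one at a time, the Laplace approximation of the annealed Ising partition function of the {\it unexplored} graph suggests the function \eqref{phi}. This function yields an approximate martingale, whose power $q-1$ is an approximate supermartingale when $1<q<2$ (Lemma \ref{step}). This is how the threshold $q=2$ enters.

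\vspace{0.2cm}
(ii) The exploration and its Brownian limit come from \cite{A}, and from \cite{NP,R,DHLS} for configuration models. A change of measure on an exploration process was used for forests in \cite{MY}. We cannot simply reweight the known limit theorems, because the surplus is of order $\log n$ and almost all of it lies in clusters that are invisible in the limit. The main work is to compute the contribution of these clusters up to a factor $1+o(1)$.

\vspace{0.2cm}
(iii) To pass to the quenched measure, we use the small subgraph conditioning of Robinson and Wormald, in the form given by Janson \cite{J}. For the second moment, we contract the edges shared by two replicas and apply the annealed result twice. Contracting subcritical pieces into ``blobs'' is a familiar device \cite{BBSW}, and the asymptotic independence that we obtain is related to the noise sensitivity studied in \cite{LP}.

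\vspace{0.2cm}
(iv) We do not treat $q\ge2$, parameters outside the window, or the metric structure of the clusters. It would be interesting to know whether the second largest tree of the supercritical arboreal gas on these graphs still has size of order $n^{2/3}$.

\vspace{0.2cm}
Section 2 contains the preliminary results and the statement of the annealed limit theorem, Proposition \ref{key}, which is proved in Section 3. Theorems \ref{main} and \ref{part} are deduced in Section 4, and Theorem \ref{comp} in Section 5. A concentration estimate is left to the Appendix.

\section{Preliminaries}
Throughout, $a=q-1\in[-1,1)$. The letters $C$ and $\kappa$ denote positive constants that may change from line to line. We write $\tO(x)$ for a quantity bounded by $|x|$ times a fixed power of $\log n$. All estimates are for $n$ large.

\subsection{Random regular graphs}
Given degrees $(d_i)$ with an even sum, attach $d_i$ half-edges to vertex $i$ and pair all the half-edges uniformly at random. The resulting multigraph is the {\it configuration model}. The random $d$-regular graph is the case of $n$ vertices of degree $d$, with $dn$ even. Its numbers $C_{k,n}$ of cycles of length $k\ge1$ converge jointly to the variables $P_k$ of Theorem \ref{part}, see \cite{W}. In particular, it is simple with probability bounded away from zero, and it is uniform given this event. So the last assertion of Theorem \ref{main} follows from the first.

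\begin{theo}\label{ssc}\cite[Theorem 1 and Lemma 1]{J}.
Put $\lambda_k=(d-1)^k/(2k)$, and let $\delta_k>-1$ satisfy $\sum_k\lambda_k\delta_k^2<\infty$. Let $Y_n\ge0$ be functions of the random $d$-regular graph such that, for every finite sequence $(j_k)$ of non-negative integers,
\[\frac{\E\big(Y_n\prod_k(C_{k,n})_{j_k}\big)}{\E(Y_n)}\to\prod_k\big(\lambda_k(1+\delta_k)\big)^{j_k},\qquad\frac{\E(Y_n^2)}{(\E Y_n)^2}\to\exp\Big(\sum_k\lambda_k\delta_k^2\Big),\]
where $(x)_j$ is the falling factorial. Then $Y_n/\E(Y_n)$ converges in law to the almost surely positive and finite variable $\prod_k(1+\delta_k)^{P_k}e^{-\lambda_k\delta_k}$.
\end{theo}

\subsection{Preliminary results}
Call an edge set {\it even} if all its degrees are even. An edge set $A$ has exactly $2^{c(A)}$ even subsets. The first lemma is the computation of \cite{C}, in a form that is uniform in the temperature.

\begin{lem}\label{ising}
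On the random $d$-regular graph, under \eqref{win},
\[\E\Big(\sum_AP_\tau(A)2^{c(A)}\Big)\le\exp(Cn^{1/3}).\]
\end{lem}
\begin{proof}
We have
\[\sum_AP_\tau(A)2^{c(A)}=\sum_{H\textrm{ even}}\tau^{|H|}=2^{-n}\sum_{\omega\in\{\pm1\}^V}\prod_{uv\in E}(1+\tau\omega_u\omega_v).\]
Suppose that $\omega$ has $j=n(1+s)/2$ positive spins. By symmetry we take $s\ge0$. To average the product, we may fix the pairing and choose the $dj$ positive half-edges at random. The mean is therefore the coefficient of $z^{dj}$ in $((1+z)^2+\tau(1-z)^2)^{dn/2}$, divided by $\binom{dn}{dj}$. This polynomial has non-negative coefficients. We evaluate it at $z=e^{2y}$ and use the entropy bounds on binomial coefficients. With $u=\tanh y$, the total contribution of $j$ is then at most $(dn+1)e^{nK_\tau(s,y)}$, where
\[K_\tau(s,y)=(d-1)\int_0^s\atanh x\,dx+d\Big(\log\cosh y-ys+\tfrac12\log(1+\tau u^2)\Big).\]
Choose $y=y(s)$ such that $\atanh s=y+\atanh(\tau_cu)$, the case $s=1$ being understood as a limit. Then $s=(1+\tau_c)u/(1+\tau_cu^2)$, so $u\le s\le3u/2$ and $\partial_yK_{\tau_c}=0$. Hence
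\[\frac{d}{ds}K_{\tau_c}(s,y(s))=\frac{\atanh(\tau_cu)}{\tau_c}-\atanh u\le-\frac{1-\tau_c^2}3u^3\le-\kappa s^3.\]
It follows that
\[K_\tau(s,y(s))\le-\kappa s^4+\frac d2|\tau-\tau_c|s^2\le Cn^{-2/3}.\]
Summing over $j$ gives the result.
\end{proof}

\begin{lem}\label{thin}
Consider a configuration model with $m$ half-edges and surplus $c$, and put $\nu=m^{-1}\sum_id_i(d_i-1)$. If $\nu<1/e$, then $\E(2^c)\le(1-e\nu)^{-1}$. Moreover, for $j$ fixed and $m$ large, the mean number of self-avoiding paths with $j$ edges is at most $2m\nu^{j-1}$.
\end{lem}
\begin{proof}
The half-edges of an even set of $j$ edges can be split into $j$ couples, each attached to a single vertex. So there are at most $(\nu m/2)^j/j!$ possible sets of half-edges. Each is paired within itself with probability
\[\frac{(2j-1)!!}{(m-1)(m-3)\cdots(m-2j+1)}\le\frac{2^jj!}{((m-1)!!)^{2j/m}}\le2^jj!\Big(\frac em\Big)^j.\]
Summing over $j$ proves the first claim. For the second, there are at most $m^2(\nu m)^{j-1}$ possible paths, and each is present with probability $(1+o(1))m^{-j}$.
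\end{proof}

We now state the annealed limit theorem. General degrees are needed because of the contraction in Section 4. For each $n$, take at most $n$ vertices, with degrees $d_i\ge0$ and masses $w_i\ge1$, such that $\ell=\sum_id_i$ is even. We call these data {\it admissible} if $\kappa n\le\ell\le Cn$, if $\max_i(d_i+w_i)=\tO(1)$, and if
\[\frac1\ell\sum_id_i(d_i-2)^2\to\sigma^2,\qquad\frac1\ell\sum_id_iw_i\to\bar w,\qquad\frac L\ell\sum_id_i(d_i-2)\to\lambda\]
for some $\sigma,\bar w\in(0,\infty)$ and $\lambda\in\R$. Here and below,
\[L=(\ell/\sigma^4)^{1/3},\qquad t_0=(\ell/\sigma)^{2/3},\qquad x_0=(\sigma^2\ell)^{1/3},\]
so that $x_0^2=\sigma^2t_0=\ell/L$ and $x_0t_0=\ell$.

\begin{prop}\label{key}
Consider the configuration model with admissible data. Let $c$ be its surplus and $M_1\ge M_2\ge\ldots$ the total masses of its components. Suppose that $0\le q<2$, $N\sim\bar wt_0$ and $\frac12\log^2n\le k_n\le n^{0.35}$. Then for every test function $F$,
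\[L^{-a/2}\,\E\Big(q^c\,\one\{c\le k_n\}\,F(M_1/N,\ldots,M_k/N)\Big)\longrightarrow\kL(F).\]
\end{prop}

\section{Proof of Proposition \ref{key}}
\subsection{Exploration and change of measure}
We reveal the pairing step by step, ignoring the vertices of degree zero. An unpaired half-edge is {\it active} if its vertex has been discovered. Let $\kF_t$ be the history after $t$ steps and $X_t$ the number of active half-edges, with $X_0=0$. Put
\[m_t=\sum d_i,\qquad D_t=\sum d_i(2-d_i),\]
where the sums are over undiscovered vertices. Note that $D_t\le m_t$ and $D_0=-(\lambda+o(1))x_0^2$. The next step is as follows.
\begin{itemize}
\item If $X_t=0$, discover a new vertex, chosen with probability proportional to its degree $\xi_t$. Then $X_{t+1}=\xi_t$. We set $p_t=0$.
\item If $X_t\ge1$, pair an active half-edge. With probability
\[p_t=\frac{X_t-1}{m_t+X_t-1},\]
its partner is active. We then call the step {\it closing} and set $\xi_t=0$. Otherwise a new vertex is discovered, with probability proportional to its degree $\xi_t$. In both cases $X_{t+1}=X_t+\xi_t-2$.
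\end{itemize}
We always have $m_{t+1}=m_t-\xi_t$ and $D_{t+1}=D_t+\xi_t(\xi_t-2)$. The surplus $c$ is the total number of closing steps. Let $c_t$ be their number among the first $t$ steps.

Let $\Q$ be the law of the same exploration, with the probability $p_t$ of a closing step replaced by $qp_t/(1+ap_t)\le2p_t$. If $\zeta$ is a stopping time, and $f$ is $\kF_\zeta$-measurable and vanishes unless $m_\zeta>0$, then comparing transition probabilities gives
\begin{equation}\label{com}
\E(q^{c_\zeta}f)=\E_\Q\Big(f\prod_{t<\zeta}(1+ap_t)\Big).
\end{equation}
Write $\E_t$ for the expectation under $\Q$ given $\kF_t$. Then
\begin{equation}\label{drift}
0\le-\frac{D_t}{m_t}-\E_t(\xi_t-2)\le2p_t\Big(2-\frac{D_t}{m_t}\Big).
\end{equation}
Only $\tO(n^{0.9})$ half-edges are met during the first $n^{0.9}$ steps. So, uniformly over $t\le n^{0.9}$ and over all histories,
\begin{equation}\label{mom}
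m_t\sim\ell,\quad D_t=o(n),\quad\E_t(\xi_t-2)^2=\sigma^2+o(1),\quad\E_t\big(\xi_t(\xi_t-2)\big)=\sigma^2+o(1),
\end{equation}
and the mean mass discovered at the next step is $\bar w+o(1)$.

Let $\eta_n$ tend to $0$ slowly enough. We say that the time $t$ is {\it regular} if the following hold.
\begin{itemize}
\item[(R1)] $X_t\le n^{0.6}$ and $m_t\ge n^{0.9}$.
\item[(R2)] If $t\le n^{0.9}$, then $|D_t-D_0-\sigma^2t|\le\eta_n(t+t_0)$. If $t>n^{0.9}$, then $D_t\ge n^{-0.11}m_t$.
\item[(R3)] If $m_t\le2n^{0.9}$, then $m_t-D_t\le n^{0.85}$.
\end{itemize}
Let $\theta$ be the first time that is not regular, and set
\[\zeta=\min\{t:X_t=0,\ m_t\le2n^{0.9}\},\qquad\kG=\{\zeta<\theta\}.\]
Note that $\zeta>n^{0.9}$. The next lemma is proved in the Appendix. Taking $q=1$ shows that it also holds for the original law $\pp$.

\begin{lem}\label{reg}
We have $\Q(\kG^c)\le\exp(-n^{0.37})$.
\end{lem}

In view of \eqref{com}, we have to study
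\[S_t=\sum_{s<t}p_s\qquad\textrm{and}\qquad S=S_{\zeta\wedge\theta}.\]
We will see that $S$ is close to $\Lambda=\frac12\log L$. Given $T>0$, we always write $t_1=\lceil Tt_0\rceil$.

\subsection{The number of active half-edges}
\begin{lem}\label{act}
There is a constant $T_0>|\lambda|+1$ such that the following hold.
\begin{itemize}
\item[(i)] If $T_0t_0\le t\le n^{0.9}$, then $\sigma^2t/2\le D_t\le2\sigma^2t$ on $\{\theta>t\}$, and
\[\E_\Q\Big(\cosh\Big(\frac{tX_t}{8\ell}\Big);\ \theta>t\Big)\le C.\]
\item[(ii)] Fix $T\ge T_0$ and put $X^*=x_0^{-1}\max_{t\le t_1}X_t$. Then, uniformly in $x\ge1$,
\[\Q(X^*\ge x,\ \theta>t_1)\le C_Tx^2\exp\Big(-(1+o(1))\frac{x^2}{2T}+C_Tx\Big).\]
\end{itemize}
\end{lem}
\begin{proof}
The bounds on $D_t$ follow from (R2). Let $s\le n^{0.9}$ be regular and let $0<y\le n^{-0.05}$. By \eqref{drift} and (R2),
\[\E_s(\xi_s-2)\le\frac{Ct_0-\sigma^2s/2}{\ell}.\]
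We use the addition formula for $\cosh$, the estimates \eqref{mom}, and the inequalities $\cosh z-1\le\sinh z\le\cosh z$ for $z\ge0$. They give
\begin{equation}\label{ch}
\E_s\cosh(yX_{s+1})\le e^{g_s}\cosh(yX_s)+C\Big(y^2+\frac{ys}\ell\Big),
\end{equation}
with the deterministic exponent
\[g_s=\Big(\frac{\sigma^2}2+o(1)\Big)y^2+y\,\frac{Ct_0-\sigma^2s/2}\ell.\]
This also holds if $X_s=0$, since the left side is then at most $1+Cy^2$.

For (i), take $y=t/(8\ell)$. If $T_0$ is large, then $\sum_{s=u}^{t-1}g_s\le-(t-u)\sigma^2y^2$ for all $0\le u\le t$. Iterating \eqref{ch}, we bound the expectation by $1+Cy^2\sum_{j\ge0}e^{-j\sigma^2y^2}\le C$.

For (ii), we may assume $xx_0\le n^{0.6}$, by (R1). Take $y=x/(Tx_0)=\kO(n^{-1/15})$ and drop the negative term of $g_s$. Apply \eqref{ch} to the process stopped at $\theta\wedge t_1$, or when it reaches $xx_0$. The mean of $\cosh(yX)$ at this stopping time is at most
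\[C_Tx^2\exp\Big((1+o(1))\frac{x^2}{2T}+C_Tx\Big).\]
Since $\cosh(yxx_0)\ge e^{x^2/T}/2$, Markov's inequality ends the proof.
\end{proof}

\subsection{An approximate martingale}
For $T_0t_0\le t<\zeta\wedge\theta$, put $U_t=p_t+\varphi_{t+1}-\varphi_t$, where
\begin{equation}\label{phi}
\varphi_t=\frac12\log\frac{m_t+X_t}{D_t}+\frac{X_t(X_t-2)}{2D_t}.
\end{equation}
We also define
\[v_t=\frac{\sigma^2X_t^2}{D_t^2}\,\one\{t\le n^{0.9}\},\qquad\varepsilon_t=n^{-1/15}\,\frac{X_t+1}{m_t}.\]

\begin{lem}\label{step}
Uniformly over these times, and over $b$ in a bounded set,
\[\log\E_t\big(e^{bU_t}\big)=\Big(\frac{b(b-1)}2+o(1)\Big)v_t+\kO(\varepsilon_t).\]
\end{lem}
\begin{proof}
We drop the index $t$ and write $J=\xi(\xi-2)$. By regularity, $\kappa n^{2/3}\le D\le m$ and $X/D=\kO(n^{-1/15})$. Hence
\begin{equation}\label{err}
\tO\Big(\frac{X+1}{D^2}\Big)+\kO\Big(\frac{X^2}{mD}\Big)=\kO(\varepsilon).
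\end{equation}
If $X=0$, then $m+X$ does not change, and
\[U=-\frac12\log\Big(1+\frac JD\Big)+\frac J{2(D+J)}=\tO(D^{-2}),\]
which proves the claim. Suppose that $X\ge1$. Then $m+X$ decreases by $2$, while $D$ increases by $J$ and $X(X-2)$ increases by $2(X-2)(\xi-2)+J$. By Taylor expansion,
\[\varphi_{t+1}-\varphi_t=-\frac1m+\frac{(X-2)(\xi-2)}D-\frac{X^2J}{2D^2}+\tO\Big(\frac X{D^2}\Big).\]
Since $p=(X-1)/m+\kO(X^2/m^2)$, we obtain
\begin{equation}\label{U}
U=\frac{X-2}D\Big(\xi-2+\frac Dm\Big)-\frac{X^2J}{2D^2}+\kO(\varepsilon).
\end{equation}
In particular, $U=\tO(n^{-1/15})$. By \eqref{drift} and \eqref{err}, the first term of \eqref{U} has mean $\kO(\varepsilon)$. If $t\le n^{0.9}$, then \eqref{mom} gives
\[\E_t(U)=-\big(\tfrac12+o(1)\big)v+\kO(\varepsilon),\qquad\E_t(U^2)=(1+o(1))v+\kO(\varepsilon).\]
If $t>n^{0.9}$, then $Xm/D^2\le n^{0.6+0.22-0.9}=n^{-0.08}$. Thus $\tO(X^2/D^2)=\kO(\varepsilon)$, and both moments are $\kO(\varepsilon)$. It remains to expand $e^{bU}$ to second order.
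\end{proof}

\begin{lem}\label{ui}
The following statements hold.
\begin{itemize}
\item[(i)] For each $b\in(-2,1)$, we have $\E_\Q(e^{b(S-\Lambda)};\kG)=\kO(1)$.
\item[(ii)] For each $\delta>0$,
\[\lim_{T\to\infty}\limsup_{n\to\infty}\Q\Big(\big|S-\Lambda-\big(S_{t_1}-\tfrac12\log T\big)\big|>\delta\Big)=0.\]
\end{itemize}
\end{lem}
\begin{proof}
Let $T_0\le T\le\sqrt L$, so that $t_1=\kO(n^{5/6})$. Let $U$, $V$ and $\kE$ be the sums of $U_t$, $v_t$ and $\varepsilon_t$ over $t_1\le t<\zeta\wedge\theta$. By Lemma \ref{step} and optional stopping, for $b$ in a bounded set,
\begin{equation}\label{sup}
\E_{t_1}\exp\Big(bU-\Big(\frac{b(b-1)}2+o(1)\Big)V-C\kE\Big)\le1.
\end{equation}
By Lemma \ref{act} (i), we have $\E_\Q(X_t^2;\theta>t)\le C\ell^2/t^2$ for $t_1\le t\le n^{0.9}$. Therefore
\begin{equation}\label{V}
\E_\Q(V)\le CT^{-3},\qquad\E_\Q\big(X_{t_1}^2/D_{t_1};\ \theta>t_1\big)\le CT^{-3}.
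\end{equation}
At regular times, $(X_t+1)/m_t\le2p_t+4/(m_t+X_t)$. The sequence $m_t+X_t$ takes each value at most twice, so
\begin{equation}\label{E}
\kE\le Cn^{-1/15}(S+\log n).
\end{equation}
Finally, on $\kG$ we have $\varphi_\zeta=o(1)$ by (R1) and (R3), and hence
\begin{equation}\label{tel}
S=S_{t_1}+\varphi_{t_1}+U+o(1).
\end{equation}
For fixed $T$, condition (R2) gives $D_{t_1}=(T-\lambda+o(1))x_0^2$ on $\{\theta>t_1\}$. On this event,
\begin{equation}\label{ph1}
\varphi_{t_1}=\Lambda-\frac12\log(T-\lambda)+\frac{X_{t_1}^2}{2D_{t_1}}+o(1).
\end{equation}

\noindent{\bf Case $0<b<1$}. Fix $T\ge T_0$ with $bT<T-\lambda$. Apply \eqref{sup} with $b_n=b+C'n^{-1/15}$ in place of $b$, where $C'$ is large. The term containing $V$ is non-negative and can be dropped. By \eqref{E} and \eqref{tel},
\[\E_\Q(e^{bS};\kG)\le2\,\E_\Q\big(e^{b_n(S_{t_1}+\varphi_{t_1})};\ \theta>t_1\big).\]
Since $S_{t_1}\le2TX^*$, it follows from \eqref{ph1} that
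\[\E_\Q(e^{b(S-\Lambda)};\kG)\le C\,\E_\Q\Big(\exp\Big(2TX^*+\frac{(b+o(1))(X^*)^2}{2(T-\lambda)}\Big);\ \theta>t_1\Big).\]
This is bounded, by Lemma \ref{act} (ii) and the choice of $T$.

\vspace{0.2cm}
\noindent{\bf Case $-2<b\le0$}. Let $\log T_0\le z\le\Lambda$ and take $T=e^z$. On $\{\theta>t_1\}$ we have $D_{t_1}\le2\sigma^2t_1$, and so $\varphi_{t_1}\ge\Lambda-z/2-C$. On $\kG\cap\{S\le\Lambda-z\}$, relations \eqref{E} and \eqref{tel} then give $\kE\le1$ and $U\le-z/2+C$. We use \eqref{V}, and \eqref{sup} with $-4$ in place of $b$, to get
\[\Q(\kG,\ S\le\Lambda-z)\le\Q(V>1)+Ce^{-2z}\le Ce^{-2z}.\]
For $z>\Lambda$ the event is empty. This proves (i).

\vspace{0.2cm}
We turn to (ii). By (i), Lemma \ref{reg} and \eqref{E}, we have $\kE\to0$ in probability. For any $K,\delta'>0$, inequality \eqref{sup} with $b=\pm K$ yields
\[\Q(|U|>\delta,\ V+\kE\le\delta')\le2\exp(-K\delta+C_K\delta').\]
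Take $K$ large and then $\delta'$ small. Together with \eqref{V}, this shows that $U\to0$ in probability, as $n\to\infty$ and then $T\to\infty$. The claim now follows from \eqref{V}, \eqref{tel} and \eqref{ph1}.
\end{proof}

\subsection{The large components}
Let $M_1^\circ\ge M_2^\circ\ge\ldots$ be the masses of the components completed by time $\zeta\wedge\theta$. The following is Aldous' argument, carried out under $\Q$.

\begin{lem}\label{exc}
Under $\Q$, the vector $(M^\circ_1/N,\ldots,M^\circ_k/N)$ and the variables $S_{\lceil Tt_0\rceil}$, for finitely many values of $T$, converge jointly in law to $(\gamma_1,\ldots,\gamma_k)$ and $\int_0^TR(s)ds$.
\end{lem}
\begin{proof}
Let $Y_t=\sum_{s<t}(\xi_s-2)$. Up to time $t_1$, its increments are $\tO(1)$ and have conditional variance $\sigma^2+o(1)$. By \eqref{drift}, (R1) and (R2), their conditional mean at a regular time $s\le t_1$ is
\[\frac{x_0}{t_0}\Big(\lambda-\frac s{t_0}+o(1)\Big).\]
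The martingale central limit theorem shows that $Y_{\lfloor ut_0\rfloor}/x_0$ converges in law to $W(u)$, uniformly on compact sets. The $j$-th component is completed when $Y$ first hits $-2j$, and $|X_t-(Y_t-\min_{s\le t}Y_s)|\le2$. So $X_{\lfloor ut_0\rfloor}/x_0$ converges to $R(u)$. As $x_0t_0=\ell$, we get $S_{t_1}\to\int_0^TR$.

By \cite[Lemma 7]{A}, these facts also imply that the pairs (starting time, duration) of the components, divided by $t_0$, converge vaguely on $[0,\infty)\times(0,\infty)$ to those of the excursions of $R$. By Azuma's inequality, with probability tending to one, the mass discovered during any interval $[s,t]\subset[0,n^{0.9}]$ is $(\bar w+o(1))(t-s)+\kO(\sqrt n)$. So it remains to exclude large components that start late.

Fix $\delta>0$ and put $h=\lceil\delta t_0\rceil$. For $T_0t_0\le t\le n^{0.9}-h$, let $y=t/(8\ell)$. At regular times $s\in[t,t+h)$, we have $\E_s(e^{y(\xi_s-2)})\le e^{-\sigma^2y^2}$. By Lemma \ref{act} (i),
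\[\Q\big(X_s\ge1\textrm{ for all }s\in[t,t+h),\ \theta\ge t+h\big)\le Ce^{-h\sigma^2y^2}\le Ce^{-\delta(t/t_0)^2/64}.\]
We sum over the multiples $t\ge Tt_0$ of $h$. Thus the probability that some component starts in $[Tt_0,n^{0.9}/2]$ and lasts more than $3h$ steps tends to zero, as $n\to\infty$ and then $T\to\infty$.

At regular times after $n^{0.9}/2$, the drift of $Y$ is at most $-n^{-0.11}$. By Azuma's inequality and a union bound, with probability tending to one, all the components that start between $n^{0.9}/2$ and $\zeta$ last fewer than $n^{0.3}$ steps. Their masses are $\tO(n^{0.3})$.
\end{proof}

\subsection{End of the proof}
Lemmas \ref{ui} (ii) and \ref{exc} show that $\int_0^TR-\frac12\log T$ is Cauchy in probability. Admissible data exist for every $\lambda$, by Lemma \ref{blob} below, so the limit \eqref{area} always exists. The same two lemmas show that $S-\Lambda$ converges in law to $\kA$, jointly with the masses.

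On $\kG$, we have $p_t\le n^{-0.3}$ for $t<\zeta$. Hence
\[e^{a(S-\Lambda)-n^{-0.3}S}\le L^{-a/2}\prod_{t<\zeta}(1+ap_t)\le e^{a(S-\Lambda)}.\]
As $a\in(-2,1)$, these variables restricted to $\kG$ are uniformly integrable, by Lemma \ref{ui} (i). Therefore $\kL(1)<\infty$. Writing $F^\circ=F(M_1^\circ/N,\ldots,M_k^\circ/N)$, we deduce from \eqref{com} that
\[L^{-a/2}\,\E(q^{c_\zeta}F^\circ;\kG)\longrightarrow\kL(F).\]
Given $\kF_\zeta$, on $\kG$, the rest of the graph is a configuration model with $n^{0.9}\le m\le2n^{0.9}$ and $\nu\le n^{-0.05}$, by (R3). Let $c'=c-c_\zeta$ be its surplus. By Lemma \ref{thin}, the conditional mean of $|q^{c'}-1|\le2^{c'}-1$ is $o(1)$. Moreover, with conditional probability $1-o(1)$, it has no self-avoiding path with $21$ edges, and then its components have mass $\tO(1)$. Both estimates are uniform. Since $F$ is bounded and Lipschitz,
\begin{equation}\label{onG}
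L^{-a/2}\,\E\big(q^cF(M_1/N,\ldots,M_k/N);\kG\big)\longrightarrow\kL(F).
\end{equation}
It remains to replace $\kG$ by $\{c\le k_n\}$. By Lemma \ref{reg},
\[\E(q^c;\ \kG^c,\ c\le k_n)\le2^{n^{0.35}}\exp(-n^{0.37}).\]
Choose $q'$ with $\max(q,1)<q'<2$. Applying \eqref{onG} to $q'$, we get
\[\E(q^c;\ \kG,\ c>k_n)\le C(q/q')^{k_n}\sqrt L.\]
Both bounds are smaller than any power of $1/n$, and the proposition follows. \qed

\section{Proof of Theorems \ref{main} and \ref{part}}
We write $r=d-1$. For a test function $F$, define
\[\Phi_F(A)=q^{c(A)}\one\{c(A)\le\log^2n\}F\Big(\frac{|\kC_1|}{N_n},\ldots,\frac{|\kC_k|}{N_n}\Big),\qquad\tilde Z(F)=\sum_AP_\tau(A)\Phi_F(A).\]

\subsection{Contraction of the old edges}
Declare each edge {\it open} with probability $\tau$, independently. We also declare some edges {\it old}, in one of two ways.
\begin{itemize}
\item[(I)] Fix a set $\Gamma$ of a bounded number of disjoint pairs of half-edges, and condition on $\Gamma\subset E$. The old edges are those of $\Gamma$. Put $\rho=0$ and $f=1$.
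\item[(II)] Each edge is old with probability $\tau$, independently of everything else. Put $\rho=\tau$ and $f=1-1/r$.
\end{itemize}
The other edges are {\it new}. A {\it blob} is a cluster of the set of old open edges, and $c_0$ denotes the surplus of this set. The mass of a blob is its number of vertices. Its degree is the number of its half-edges that belong to new open edges.

Let $\kH$ be the $\sigma$-field generated by the old edges, their states, and the set of half-edges that belong to new open edges. Given $\kH$, the pairing of this last set is uniform. So the new open edges form a configuration model on the blobs. The masses of its components are the sizes of the open clusters, and its surplus plus $c_0$ is the surplus of the open set.

\begin{lem}\label{blob}
There are events $\mathcal T_n\in\kH$, of probability at least $1-\exp(-\log^3n)$, such that every sequence of blob data taken from these events is admissible, with the value $\lambda$ of \eqref{win} and with
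\[L\sim fL_n,\qquad\bar wt_0\sim N_n.\]
\end{lem}
\begin{proof}
In case (I) the blobs are bounded. In case (II) the exploration of a blob is dominated by a branching process with bounded offspring, whose mean after the first generation is $r\tau^2\le0.6$. So all the blobs have at most $\log^4n$ vertices, except with probability $\exp(-\kappa\log^4n)$.

For a half-edge of a new open edge, let $\xi$ and $w$ be the degree and the mass of its blob. The four sums in the definition of admissibility are the sums of $1$, $(\xi-2)^2$, $w$ and $\xi-2$ over these half-edges. Restrict them to blobs with at most $\log^4n$ vertices. They then change by $\tO(1)$ when two edges are switched, or when the marks of an edge are changed. By Azuma's inequality, they are within $n^{0.6}$ of their means, except with probability $\exp(-n^{0.1})$.

An exploration with $\tO(1)$ steps agrees with that of the $d$-regular tree, except with probability $\tO(1/n)$. Up to an error $\tO(1)$, each mean is therefore $dn(1-\rho)\tau$ times the corresponding mean on the tree. On the tree, $\xi-1$ is the sum of $r$ independent terms. Each equals $1$ with probability $(1-\rho)\tau$, a copy of $\xi-1$ with probability $\rho\tau$, and $0$ otherwise. With $\nu=\E(\xi-1)$, this gives
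\[\nu-1=\frac{r\tau-1}{1-r\rho\tau},\qquad\E\big((\xi-1)(\xi-2)\big)=\frac{(r-1)\nu^2}{r(1-r\rho\tau)}.\]
Also $\E(w)=1/(1-r\rho\tau)$. Since $1-r\rho\tau\to f$, we obtain
\[\frac\ell n\to\frac{fd}r,\qquad\sigma^2=\frac{r-1}{fr},\qquad\bar w=\frac1f,\qquad\frac1\ell\sum_id_i(d_i-2)=\frac{\lambda+o(1)}{fL_n}.\]
Substituting these values in the definitions of $L$ and $t_0$ proves the lemma.
\end{proof}

Let $A$ be the set of open edges and put $\psi=q^{c_0}\one\{c_0\le\log^2n\}$. Proposition \ref{key} implies that, uniformly on $\mathcal T_n$,
\begin{equation}\label{cond}
\E(\Phi_F(A)\mid\kH)=(fL_n)^{a/2}\,\psi\,\Big(\kL(F)+o(1)+\kO\big(\one\{c_0>\tfrac12\log^2n\}\big)\Big).
\end{equation}
Indeed, if $c_0\le\frac12\log^2n$, we take $k_n=\log^2n-c_0$. Otherwise, we bound $F$ by a constant and take $k_n=\log^2n$. The estimate is uniform, also in $\Gamma$, because the proposition applies to every admissible sequence. Since $|\Phi_F|$ and $\psi$ are $\kO(2^{\log^2n})$, the complement of $\mathcal T_n$ contributes less than any power of $1/n$ to the truncated moments below.

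\subsection{The first moment}
By \eqref{cond} in case (I),
\begin{equation}\label{first}
\E\tilde Z(1)\sim\kL(1)L_n^{a/2},\qquad\E\big(\tilde Z(1)\mid\Gamma\subset E\big)\sim\E(q^{c_0})\,\E\tilde Z(1).\end{equation}
Write $\prod_k(C_{k,n})_{j_k}$ as a sum over lists of distinct cycles, and let $\Gamma$ be the union of a list. The mean number of vertex-disjoint lists tends to $\prod_k\lambda_k^{j_k}$, and for these lists $\E(q^{c_0})=\prod_k(1+a\tau^k)^{j_k}$. The mean number of other lists is $\kO(1/n)$. So $Y_n=\tilde Z(1)$ satisfies the first condition of Theorem \ref{ssc}, with
\begin{equation}\label{del}
\delta_k=ar^{-k}\ge-\tfrac12,\qquad\exp\Big(\sum_k\lambda_k\delta_k^2\Big)=\Big(1-\frac1r\Big)^{-a^2/2}.
\end{equation}

We next show that the truncation is harmless, namely that
\begin{equation}\label{trunc}
\E\big(Z_n-\tilde Z(1)\big)=o(1/n).
\end{equation}
Work in case (I) with $\Gamma=\emptyset$, and write $c=c(A)$. Choose $b\in(0,1)$ with $q<2^b$. The left side of \eqref{trunc} is at most $(q2^{-b})^{\log^2n}\,\E(2^{bc})$, so it suffices to bound $\E(2^{bc})$ by a power of $n$.

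Let $\mathcal B$ be the event that $c>n^{0.35}$, or that one of the four sums of Lemma \ref{blob} deviates from its mean by more than $Kn^{2/3}$. These sums now have bounded differences. By Lemma \ref{ising} and Azuma's inequality,
\[\pp(\mathcal B)\le2^{-n^{0.35}}e^{Cn^{1/3}}+8e^{-\kappa K^2n^{1/3}}.\]
For $K$ large, H\"older's inequality and Lemma \ref{ising} give
\[\E(2^{bc};\mathcal B)\le e^{Cn^{1/3}}\pp(\mathcal B)^{1-b}\le1.\]
Any sequence of data with deviations at most $Kn^{2/3}$ has a subsequence that is admissible for some value of $\lambda$. Therefore Proposition \ref{key}, with weight $2^b$, gives $\E(2^{bc};\mathcal B^c)=\kO(\sqrt{L_n})$. This proves \eqref{trunc}.

\subsection{The second moment}
We now work in case (II). The open set $A$ and the old set $A'$ are independent samples of $P_\tau$ on the same graph, and $c_0=c(A\cap A')$.

\begin{lem}\label{over}
The variable $c_0$ converges in law to a Poisson variable with mean $-\frac12\log f$. Moreover, $\E(z^{c_0};c_0\le\log^2n)=\kO(1)$ for every $z\ge1$.
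\end{lem}
\begin{proof}
We may restrict to the event that all the blobs have at most $\log^4n$ vertices. Condition on the explorations of at most $\log^2n$ blobs, and explore the blob of a vertex $v$ outside them. Stop if its size exceeds $\log^4n$, and let $c^v$ be the surplus found.

This exploration lasts at least $t$ steps with probability at most $Ce^{-\kappa t}$. At step $t$, it returns to one of its own vertices with conditional probability at most $Ct/n$. Hence $c^v\ge1$ with conditional probability at most $C/n$, and $c^v\ge j$ with conditional probability at most $(\tO(1)/n)^j$. So the conditional mean of $z^{c^v}-1$ is at most $C/n$.

Expand $z^{c_0}$ as the product, over all blobs, of $1+(z^{\textrm{surplus}}-1)$, and choose a vertex in each selected blob. We get
\[\E(z^{c_0};c_0\le\log^2n)\le o(1)+\sum_{j\le\log^2n}\frac{n^j}{j!}\Big(\frac Cn\Big)^j=\kO(1).\]
The same estimates show that, with probability tending to one, no blob has surplus two or more. Then $c_0$ is the number of cycles in $A\cap A'$. The mean number of those with length $k$ is $(1+o(1))r^{-k}/(2k)$, uniformly for $k\le\log^4n$. For bounded $k$, these counts are asymptotically independent Poisson variables, being thinnings of the $C_{k,n}$. Finally, $\sum_kr^{-k}/(2k)=-\frac12\log f$.
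\end{proof}

We have $\E(\tilde Z(F)^2)=\E(\Phi_F(A)\Phi_F(A'))$, and $\Phi_F(A')$ is $\kH$-measurable. So we can replace $\Phi_F(A)$ by the right side of \eqref{cond}. Now exchange the roles of the two sets, so that $A$ is old and $A'$ is open. This leaves $c_0$ and $\psi$ unchanged, so they are measurable for the new $\sigma$-field. We apply \eqref{cond} again, to $F$ in the main term and to the constant function in the error terms. This gives
\[\frac{\E(\tilde Z(F)^2)}{(fL_n)^a}=\big(\kL(F)^2+o(1)\big)\E(\psi^2)+\kO\Big(\E\big(\psi^2;\ c_0>\tfrac12\log^2n\big)\Big)+o(1).\]
By Lemma \ref{over}, the second term tends to zero and $\E(\psi^2)\to f^{-(q^2-1)/2}$. Since $a-(q^2-1)/2=-a^2/2$, we conclude that
\begin{equation}\label{second}
L_n^{-a}\,\E\big(\tilde Z(F)^2\big)\longrightarrow\Big(1-\frac1r\Big)^{-a^2/2}\kL(F)^2.
\end{equation}

\subsection{Conclusion}
By \eqref{first}, \eqref{del} and \eqref{second}, Theorem \ref{ssc} applies to $\tilde Z(1)$. As $Z_n\ge\tilde Z(1)$, estimate \eqref{trunc} transfers its conclusion to $Z_n$. This proves Theorem \ref{part}.

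For Theorem \ref{main}, subtract a constant from $F$ so that $\kL(F)=0$. Then
\[|\E_{\mu_n}F|\le\frac{|\tilde Z(F)|+\|F\|_\infty\big(Z_n-\tilde Z(1)\big)}{Z_n}.\]
Divide the numerator and the denominator by $L_n^{a/2}$. The numerator tends to zero in probability, by \eqref{trunc} and \eqref{second}. The denominator converges in law to a positive variable, by Theorem \ref{part}. \qed

\section{Proof of Theorem \ref{comp}}
Define $\Phi_F$ as before, with $N_n=n^{2/3}$. By adding a constant, we may assume $F\ge1$. Put $\beta=\tau/(1-\tau)$. Let $G^*$ be the multigraph with a Poisson number of edges, of mean $\beta n^2/2$, whose endpoints are independent and uniform. Given its degrees, $G^*$ is a configuration model. Given that it is simple, its law is $P_\tau$.

Except with probability $\exp(-\log^3n)$, its degrees are at most $\log^4n$ and the four sums are within $n^{0.6}$ of their means. This follows from Azuma's inequality as in Lemma \ref{blob}, after conditioning on the number of edges. The moments of a degree are those of a Poisson variable with mean $n\beta$, up to $\kO(1/n)$. So the data are admissible, with $\ell\sim n$, $\sigma=\bar w=1$ and the given $\lambda$. This remains true if a bounded edge set $\Gamma$ is added and contracted. By Proposition \ref{key},
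\[n^{-a/6}\,\E\,\Phi_F(G^*+\Gamma)=q^{c(\Gamma)}\kL(F)+o(1).\]

Let $K$ count the loops and the pairs of parallel edges of $G^*$. Their mean numbers tend to $\frac12$ and $\frac14$, and overlapping lists of such objects have total intensity $\kO(1/n)$. The Mecke formula for Poisson processes then gives
\[\frac{\E\big((K)_j\Phi_F(G^*)\big)}{\E\,\Phi_F(G^*)}\longrightarrow\Big(\frac{3q}4\Big)^j.\]
By the method of moments,
\[\E(\Phi_F(G^*);K=0)\sim e^{-3q/4}n^{a/6}\kL(F).\]
Dividing by the same relation for $F=1$ proves the theorem for $\mu_n$ conditioned on $c\le\log^2n$. It also shows that $\tilde Z(1)\ge\kappa n^{a/6}$. As in the proof of \eqref{trunc}, it now suffices to check that $Z_n=\kO(n)$ when $1<q<2$.

We use the coloring of \cite{BGJ} and the two-state bound of \cite{BBC}. Color each cluster red with probability $1/q$. The number of red vertices minus $n/q$ is a centered variable, whose fourth moment is at most $C$ times the square of its variance. So it is non-negative with probability at least $\kappa$, whatever $A$ is. The other clusters receive the weight $a<1$, and their number is at least their number of vertices minus their number of edges. Hence
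\[q^n(1+\beta)^{\binom n2}Z_n=\sum_A(q\beta)^{|A|}q^{k(A)}\le C\sum_{j\ge n/q}\binom nj(1+q\beta)^{\binom j2}a^{n-j}\Big(1+\frac{q\beta}a\Big)^{\binom{n-j}2}.\]
Let $x=j/n-1/q$, and let $I(x)$ be the relative entropy of the Bernoulli law of mean $1/q+x$ with respect to that of mean $1/q$. The last inequality gives
\[Z_n\le C\sum_{j\ge n/q}\exp\Big(-nI(x)+\frac{\beta n^2q^2x^2}{2a}\Big).\]
Since $1/q>\frac12$, we have $I'''\ge\kappa$ for $x\ge0$, and thus $I(x)\ge q^2x^2/(2a)+\kappa x^3$. Each term is therefore at most $\exp(Cn^{2/3}x^2-\kappa nx^3)\le C$. \qed

\section{Appendix: Proof of Lemma \ref{reg}}
There are at most $\ell$ steps. We bound the probability that each condition fails at a time $\theta\le\zeta$, all the earlier times being regular.

\subsection{Conditions (R2) and (R3)}
Choose $\eta_n\ge1/\log n$ larger than twice the last error term in \eqref{mom}, which is uniform in $q\in[0,2]$. By Azuma's inequality, the first part of (R2) fails with probability at most $\exp(-n^{0.6})$.

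The order in which the vertices are discovered can be generated by independent exponential clocks of rates $d_i$. Put
\[\bar m(u)=\sum_id_ie^{-d_iu},\qquad\bar D(u)=\sum_id_i(2-d_i)e^{-d_iu}.\]
Apply the Dvoretzky--Kiefer--Wolfowitz inequality to each of the $\tO(1)$ degree classes, with deviation $n^{0.69}$. Except with probability $\exp(-n^{0.38})$, we then have for all $t$
\[|m_t-\bar m(u_t)|\le n^{0.7},\qquad|D_t-\bar D(u_t)|\le n^{0.7},\]
where $u_t$ is the clock of the last discovered vertex.

The ratio $\bar D/\bar m$ is non-decreasing, as its derivative is a variance. By the first part of (R2), it is at least $\kappa n^{-0.1}$ at step $\lfloor n^{0.9}\rfloor$. At later steps with $m_t\ge n^{0.9}/2$, we thus have
\[D_t\ge\kappa n^{-0.1}(m_t-n^{0.7})-n^{0.7}\ge n^{-0.11}m_t.\]
This is the second part of (R2).

Let $n_1$ be the number of vertices of degree one. We have
\[\frac{\sigma^2\ell}2\le\tO(1)\sum_id_i|d_i-2|=\tO(1)\,(2n_1-D_0),\]
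so $n/n_1=\tO(1)$. If $m_t\le2n^{0.9}$, then $n_1e^{-u_t}\le3n^{0.9}$, and hence $e^{-u_t}=\tO(n^{-0.1})$. Only the degrees $d_i\ge2$ contribute to $\bar m-\bar D$. Therefore
\[m_t-D_t\le\tO(ne^{-2u_t})+2n^{0.7}=\tO(n^{0.8}),\]
which gives (R3).

\subsection{Condition (R1)}
Let $y=n^{-0.22}$. At a regular time, \eqref{drift} gives
\[\E_t\big(e^{yX_{t+1}}\big)\le e^{yX_t}\exp\Big(-\frac{yD_t}{m_t}+\tO(y^2)\Big)+2,\]
where the last term covers the case $X_t=0$. For $t\ge n^{0.8}$, we have $D_t/m_t\ge\kappa n^{-0.2}$, and the exponent is negative. For $t<n^{0.8}$, we have $D_t/m_t\ge-Cn^{-1/3}$, and the exponent is at most $\tO(n^{-0.44})$. Thus
\[\E_\Q\big(e^{yX_t};\ t\le\theta\wedge\zeta\big)\le(2t+1)\exp\big(\tO(n^{0.36})\big).\]
Since $yn^{0.6}=n^{0.38}$, the bound on $X_t$ fails with probability at most $\exp(-n^{0.38}/2)$.

Finally, suppose that $\theta\le\zeta$ and $m_\theta<n^{0.9}$. After $m_t$ first drops to $2n^{0.9}$ or below, there are then at least $n^{0.8}$ regular steps, all with $X_t\ge1$. By (R3), each has drift at most $-\frac12$, and at the first of them $X_t\le n^{0.6}$. By Azuma's inequality, this has probability at most $\exp(-n^{0.7})$. Adding the four bounds proves the lemma. \qed

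\end{document}
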